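\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Alg}{\mathrm{A}}
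\newcommand{\ev}[1]{\langle #1\rangle}

\title{Tautological rings of Jacobians of curves of given gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the tautological ring, modulo algebraic equivalence, of the Jacobian of a very general trigonal curve of any genus $g$.
Beauville described this ring up to an undetermined integer $k\leq g/3$, and we prove that $k=\lfloor g/3\rfloor$.
We also prove that, for a very general $d$-gonal curve, Beauville's $d-1$ generators satisfy no relation in codimension at most $2g/(d+1)$.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The tautological ring of a Jacobian}
A curve sits inside its Jacobian, and adding and intersecting copies of it produces many algebraic cycles.
In cohomology these are all polynomials in the theta divisor.
Modulo algebraic equivalence they carry more information, and it is difficult to decide which of them vanish.

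We work over $\CC$, and all cycles have rational coefficients.
We write $\Alg(X)$ for the group of cycles on $X$ modulo algebraic equivalence.
Let $C$ be a smooth projective curve of genus $g\geq 2$ with Jacobian $J$, and let $[k]:J\to J$ be multiplication by $k$.
The class of $C$ in $\Alg(J)$ has a \emph{Beauville decomposition} \cite{Bea86}
$$
C=\sum_{s=0}^{g-1}C_{(s)},\qquad [k]_*C_{(s)}=k^{s+2}C_{(s)}.
$$
The Fourier transform $\cF$ is a linear automorphism of $\Alg(J)$ that turns the Pontryagin product $*$ into the intersection product.
We put
$$
p_i:=-\cF(C_{(i-1)})\in \Alg^i(J),\qquad \theta:=p_1,\qquad \eta:=p_2.
$$
The class $\theta$ is that of the theta divisor.

\begin{defn}[\cite{Bea04}]
The \emph{tautological ring} $R(C)\subset\Alg(J)$ is the $\QQ$-subalgebra generated by the $p_i$.
\end{defn}

Beauville proved that $R(C)$ is the smallest subspace that contains $C$ and is stable under both products and under the operators $[k]_*$ and $[k]^*$.
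The remaining problem is to find the relations among the $p_i$.

\subsection{Curves of given gonality}
Pencils on $C$ force relations.
If $C$ has a map of degree $d$ to $\PP^1$, a theorem of Colombo and van Geemen \cite{CvG93} gives
\begin{equation}\label{eq:CvG}
p_i=0\quad\text{for } i\geq d.
\end{equation}
For hyperelliptic curves this says that $R(C)=\QQ[\theta]/(\theta^{g+1})$.
In the next case one has the following result.

\begin{thm}[{\cite[Corollary 4.3]{Bea04}}]\label{thm:beauville}
If $C$ is trigonal of genus $g$, there is an integer $k\leq g/3$ such that
$$
R(C)=\QQ[\theta,\eta]/(\theta^{g+1},\theta^{g-2}\eta,\dots,\theta^{g+1-3k}\eta^k,\eta^{k+1}).
$$
\end{thm}

The value of $k$ is left open there.
Finding it requires showing that powers of $\eta$ are not algebraically trivial, although from $\eta^2$ onwards both their cohomology classes and their Abel--Jacobi invariants vanish.

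\subsection{Main results}
Let $\cH_{g,d}$ be the Hurwitz space of connected, simply branched covers of $\PP^1$ of degree $d\geq3$ and genus $g$.
It is irreducible.
By a \emph{very general $d$-gonal curve} we mean the source of a very general point of $\cH_{g,d}$.
Our first result determines Beauville's integer for such curves when $d=3$.

\begin{mainthm}[= Theorem \ref{thm:trigonal}]\label{main:trigonal}
Let $C$ be a very general trigonal curve of genus $g$. Then
$$
R(C)=\QQ[\theta,\eta]/(\theta^a\eta^r \mid a+3r>g).
$$
In other words, $k=\lfloor g/3\rfloor$ in Theorem \ref{thm:beauville}.
\end{mainthm}

In particular, the $r$-th Pontryagin power of the Ceresa cycle $C-[-1]_*C$ is non-zero modulo algebraic equivalence exactly when $3r\leq g$ (Corollary \ref{cor:ceresa}).

Our second result concerns all gonalities.
It says that \eqref{eq:CvG} accounts for every relation in a range of codimensions that grows linearly with the genus.

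\begin{mainthm}[= Theorem \ref{thm:dgonal}]\label{main:dgonal}
Let $C$ be a very general $d$-gonal curve of genus $g$.
The monomials
$$
p_1^{a_1}\cdots p_{d-1}^{a_{d-1}}\qquad\text{with}\qquad \sum_i i(i+2)a_i\leq 2g
$$
are linearly independent in $R(C)$.
In particular, $R(C)$ agrees with the polynomial ring on $p_1,\dots,p_{d-1}$ in codimension at most $2g/(d+1)$.
\end{mainthm}

\begin{remark}
For fixed $d$ a linear range is best possible up to the constant, since $R(C)$ vanishes in codimension greater than $g$.
For $d\geq4$ we do not determine the whole ring.
\end{remark}

\subsection{Connections to other work}
Many relations in $R(C)$ are known.
Polishchuk \cite{Pol05} found relations that hold for all curves and conjectured that a very general curve satisfies no others.
Herbaut \cite{Her07} and van der Geer--Kouvidakis \cite{vdGK07} extended \eqref{eq:CvG} to linear series of higher dimension (see also \cite{Moo09}), and Marini \cite{Mar05} listed the rings that might occur for $g\leq8$.
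These results bound $R(C)$ from above.

Lower bounds are scarcer.
Ceresa \cite{Cer83} proved that $p_2\neq0$ for a very general curve of genus $g\geq3$.
Collino and Pirola \cite{CP95} gave an infinitesimal proof, and Shnidman and Sweeting \cite{SS26} have recently obtained non-vanishing criteria for the Ceresa cycle from semistable reduction.
Fakhruddin \cite{Fak96} proved that $p_3\neq0$ for a very general curve of genus $g\geq11$.
The work closest to ours is that of Voisin \cite{Voi14}.
She constructed an infinitesimal invariant for cycles modulo algebraic equivalence, and computed it on a family introduced by Ikeda \cite{Ike03} to show that $p_{e-2}\neq0$ for a very general plane curve of degree $e$.
These theorems concern one generator at a time, whereas ours concern products.
We know of no earlier proof that $\eta^2\neq0$ for a trigonal curve.

Detecting cycles by pairing their variation with holomorphic forms is an idea of Mumford \cite{Mum69}, and its use for algebraic equivalence goes back to Nori \cite{Nor93}.
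Our Proposition \ref{prop:rigidity} is a dual form of Voisin's criterion, for which we give a direct proof.
The computation in Lemma \ref{lem:quartic} is the adjoint form argument of \cite{CP95}, and the curves in Lemma \ref{lem:ikeda} are those of \cite{Ike03,Voi14}.
External products of cycles on independently varying varieties have been studied for rational equivalence and higher Chow groups, for instance in \cite{RS01}.

We add two things to these ingredients.
The first is a class of test forms that is closed under products and isolates the coefficient of one monomial in a relation.
The second is a set of degenerations, inside the closure of the $d$-gonal locus, on which such forms exist.
For $d=3$ we use chains of plane quartics, each carrying a triple cover of $\PP^1$ with two totally ramified points.
Each factor $\eta$ then costs exactly three units of genus, which is why Theorem \ref{main:trigonal} is sharp.

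\section{Preliminaries}
Throughout, the base $B$ of a family is a smooth irreducible quasi-projective variety.
A \emph{family of curves} is smooth and projective, with connected fibers, unless stated otherwise.

\subsection{Relations in families}\label{sec:families}
Let $\cA\to B$ be a projective abelian scheme and let $Z\in\CH^c(\cA)$.
We use two standard consequences of the countability of the components of relative Chow varieties (cf.\ \cite{Nor93,Voi14}).
\begin{itemize}
\item[(A)] The set of $b\in B$ with $Z_b=0$ in $\Alg(\cA_b)$ is a countable union of closed subsets.
If it contains a dense open subset, it is therefore all of $B$.
\item[(B)] Suppose this set is all of $B$.
After replacing $B$ by an \'etale cover of a dense open subset, there are a family of curves $\Gamma\to B$, sections $\sigma_0,\sigma_1$ and a cycle $W\in\CH^c(\cA\times_B\Gamma)$ such that $Z=\sigma_1^*W-\sigma_0^*W$.
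\end{itemize}

Fix $g$ and $d$, and let $N=\max(g,d)$.
Inverting a Vandermonde matrix, choose $c_{s,k}\in\QQ$ such that
\begin{equation}\label{eq:vandermonde}
\sum_{k=1}^N c_{s,k}\,k^{t+2}=\delta_{st},\qquad 0\leq s,t<N.
\end{equation}
For a cycle $Z$ of relative dimension one on $\cA$ we put $Z^{[s]}=\sum_k c_{s,k}[k]_*Z$.
Given a polynomial $P\in\QQ[x_1,\dots,x_N]$, we write
$$
P\ev{Z}:=P(Z^{[0]},\dots,Z^{[N-1]}),
$$
where the right-hand side is computed with the relative Pontryagin product.
This operation commutes with restriction to fibers and with push-forward by homomorphisms, and it respects algebraic equivalence on fibers.

For a curve $C$ of genus $g$ we have $C^{[s]}=C_{(s)}$ in $\Alg(J)$.
If $P$ is homogeneous of degree $n$, where every variable has degree one, then $P\ev{C}$ is a cycle of dimension $n$ and
$$
\cF(P\ev{C})=(-1)^nP(p_1,\dots,p_N).
$$
It follows that the ideal of relations among the $p_i$ is homogeneous.

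\begin{defn}
A \emph{$(g,d)$-relation} is a homogeneous polynomial $P$ such that $P\ev{C}=0$ in $\Alg(J)$ for every cover $C\to\PP^1$ in $\cH_{g,d}$.
\end{defn}

A finite \'etale cover of $\cH_{g,d}$ carries a universal curve with a section, and there are only countably many polynomials $P$.
By (A), the homogeneous relations among the $p_i$ on a very general $d$-gonal curve are therefore exactly the $(g,d)$-relations.

\subsection{Degenerations of covers}
An \emph{admissible cover} of degree $d$ is a finite map $X\to Y$ of degree $d$ between connected nodal curves such that:
\begin{itemize}
\item the nodes of $X$ are the preimages of the nodes of $Y$, and the two branches at each node of $X$ have the same ramification index;
\item the map is simply branched away from the nodes;
\item $Y$, marked with the simple branch points, is a stable curve of genus zero.
\end{itemize}
Harris and Mumford \cite[\S4]{HM82} proved that every admissible cover is a limit of smooth simply branched covers of $\PP^1$ of the same degree and genus.
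Recall that $X$ is of \emph{compact type} if its dual graph is a tree.

\begin{lem}\label{lem:specialization}
Let $X$ be a curve of compact type and genus $g$ which is the source of an admissible cover of degree $d$.
Let $C_1,\dots,C_n$ be distinct components of $X$ of positive genus, with Jacobians $J_1,\dots,J_n$.
Then every $(g,d)$-relation $P$ satisfies
$$
P\ev{C_1+\dots+C_n}=0\quad\text{in }\Alg(J_1\times\dots\times J_n),
$$
where $C_i$ is embedded in the $i$-th factor.
\end{lem}
\begin{proof}
Choose a family of nodal curves $\cX\to\Delta$ over a smooth pointed curve, with special fiber $X$ and all other fibers in $\cH_{g,d}$.
Resolving the singularities of $\cX$ inserts reduced chains of rational curves at the nodes, so we may assume that $\cX$ is smooth.
After an \'etale base change we may also assume that there is a section.

The relative Jacobian $\cJ\to\Delta$ is an abelian scheme, and its special fiber is the product of the Jacobians of the components of $X$.
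The Abel--Jacobi map extends to a morphism $\iota:\cX\to\cJ$, because $\cX$ is smooth and the fibers of $\cJ$ contain no rational curves.
If $x,x'$ are smooth points of the special fiber lying on the same component, then $\cO(x-x')$ has degree zero on every component and represents $\iota(x)-\iota(x')$.
Hence $\iota$ restricts on each component to a translate of the Abel--Jacobi map of that component.

The cycle $P\ev{\iota_*[\cX]}$ is algebraically trivial on all the other fibers, so by (A) it is algebraically trivial on the special fiber.
Pushing forward to $J_1\times\dots\times J_n$ contracts the remaining components and gives the result.
\end{proof}

\subsection{Pairing cycles with forms}
Let $\cY\to B$ be smooth and projective of relative dimension $n$, and let $Y$ be the fiber over $b\in B$.
Let $T\subset T_bB$ be a subspace of dimension $j$, with annihilator $T^\perp\subset T_b^*B$.
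The vector bundle
$$
\Omega_{\cY,T}:=(\Omega_\cY|_Y)/(T^\perp\otimes\cO_Y)
$$
fits into an exact sequence
\begin{equation}\label{eq:extension}
0\to T^*\otimes\cO_Y\to\Omega_{\cY,T}\to\Omega_Y\to0,
\end{equation}
whose extension class is the Kodaira--Spencer map restricted to $T$.
We put
$$
H^{p,q}_T(\cY):=H^q(Y,\wedge^p\Omega_{\cY,T}).
$$
These groups form a graded-commutative algebra, contravariant for morphisms over $B$, and $T^*\subset H_T^{1,0}(\cY)$.
After fixing a generator of $\wedge^jT^*$ we have $\wedge^{n+j}\Omega_{\cY,T}\cong K_Y$, and hence a trace map
$$
\int_Y:H^{n+j,n}_T(\cY)\to\CC.
$$
Restricting the cycle class in $H^c(\cY,\Omega^c_\cY)$ gives a map $\cl_T:\CH^c(\cY)\to H_T^{c,c}(\cY)$.

\begin{defn}
Let $\cA\to B$ be a projective abelian scheme of relative dimension $n+c$, with fiber $A$ over $b$.
For $Z\in\CH^c(\cA)$ and $\xi\in H_T^{n+j,n}(\cA)$ we define
$$
I(Z,\xi):=\int_A\cl_T(Z)\,\xi .
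$$
We call $\xi$ a \emph{test class} if $\varphi\,\xi=0$ in $H_T^{n+j+1,n}(\cA)$ for all $\varphi\in T^*$.
\end{defn}

\begin{lem}\label{lem:projection}
Let $f:\cY\to\cA$ be a morphism over $B$, with $\cY\to B$ as above.
Up to a non-zero constant depending only on $n$, $c$ and $j$, we have
$$
I(f_*[\cY],\xi)=\int_Yf^*\xi .
$$
\end{lem}
\begin{proof}
Neither side changes if we replace $B$ by a smooth locally closed subvariety with tangent space $T$ at $b$.
We may thus assume $T=T_bB$, so that $\dim\cY=n+j$.
The class of $f_*[\cY]$ in $H^c(\cA,\Omega_\cA^c)=\operatorname{Ext}^c(\Omega_\cA^{n+j},K_\cA)$ is the composition
$$
\Omega_\cA^{n+j}\to Rf_*K_\cY\to K_\cA[c]
$$
of the pull-back of forms with the Grothendieck trace.
After twisting by $K_B^{-1}$, the second arrow is the trace for the relative dualizing sheaves.
Both families are smooth over $B$, so it restricts over $b$ to the trace $Rf_*K_Y\to K_A[c]$.
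The induced map $H^n(Y,K_Y)\to H^{n+c}(A,K_A)$ is compatible with $\int_Y$ and $\int_A$, which proves the formula.
\end{proof}

Test classes do not see algebraically trivial cycles (compare \cite[\S1.2]{Voi14}):

\begin{prop}\label{prop:rigidity}
Suppose that $Z\in\CH^c(\cA)$ is algebraically trivial on every fiber.
There is a dense open subset $U\subset B$ such that $I(Z,\xi)=0$ for all $b\in U$, all $T\subset T_bB$ and all test classes $\xi$.
\end{prop}
\begin{proof}
The pairing $I$ is unchanged by \'etale base change.
By (B) we may therefore assume $Z=\sigma_1^*W-\sigma_0^*W$, and we prove the vanishing at every $b$.

Let $D=\Gamma_b$.
Cover $D$ by affine open subsets $D'$, each with a regular function $u$ on a neighborhood of $D'$ in $\Gamma$ such that $du$ trivializes $K_{D'}$.
The choice of $u$ gives a splitting
$$
\Omega_{\cA\times_B\Gamma}|_{A\times D'}=\mathrm{pr}_A^*(\Omega_\cA|_A)\oplus\cO\,du .
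$$
Restrict the class of $W$ to $A\times D'$ and reduce modulo $T^\perp$.
By the K\"unneth formula the result is
$$
w_0+du\wedge w_1,\qquad w_0\in H_T^{c,c}(\cA)\otimes\cO(D'),\quad w_1\in H_T^{c-1,c}(\cA)\otimes\cO(D').
$$
If $u'$ is another choice, then $du=\lambda\,du'+\varphi$ on the overlap, for a regular function $\lambda$ and a regular $T^*$-valued function $\varphi$.
Thus $w_0$ changes by $\varphi\,w_1$, whose product with $\xi$ is zero.
The functions $\int_Aw_0\,\xi$ therefore glue to a regular function $h$ on $D$.
Since $D$ is projective and connected, $h$ is constant.

Now let $\sigma$ be a section of $\Gamma\to B$, and choose $D'$ containing $\sigma(b)$.
The form $\sigma^*du$ restricts to an element $\varphi_\sigma\in T^*$, and
$$
\cl_T(\sigma^*W)=w_0(\sigma(b))+\varphi_\sigma\, w_1(\sigma(b)).
$$
Using again that $\xi$ is a test class, we find $I(\sigma^*W,\xi)=h(\sigma(b))$.
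Hence $I(Z,\xi)=h(\sigma_1(b))-h(\sigma_0(b))=0$.
\end{proof}

\section{Test classes and relations in the tautological ring}
\subsection{Isolating a monomial}
Let $\cC\to B$ be a family of curves with a section, and let $\iota:\cC\to\cJ$ be the Abel--Jacobi map.
Let $C$ be the fiber over $b$ and let $T\subset T_bB$.
The connecting map of \eqref{eq:extension} is
$$
\kappa_T:H^0(C,K_C)\to T^*\otimes H^1(C,\cO_C).
$$
We identify $H^1(C,\cO_C)$ with $H^0(C,K_C)^*$ by Serre duality.
Up to a fixed sign we then have
\begin{equation}\label{eq:KS}
\kappa_T(\omega)(\tau)(\omega')=\mathrm{KS}(\tau)\cdot\omega\omega',\qquad\tau\in T,
\end{equation}
where the Kodaira--Spencer class $\mathrm{KS}(\tau)\in H^1(C,T_C)$ is paired with the quadratic differential $\omega\omega'$.

The map $\iota^*$ is an isomorphism on global $1$-forms and on $H^1(\cO)$ of the fibers.
It therefore identifies the connecting maps for $\cJ$ and $\cC$, and gives an isomorphism $H_T^{1,0}(\cJ)\cong H^{1,0}_T(\cC)$.

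\begin{defn}\label{def:block}
The family $\cC\to B$ is a \emph{block of level $s$} if, for every $b$ in a dense open subset of $B$, there are a subspace $T\subset T_bB$ of dimension $s$, a class $v\in H^1(C,\cO_C)$ and sections $\alpha_0,\dots,\alpha_s\in H_T^{1,0}(\cC)$ such that:
\begin{enumerate}
\item $T^*\otimes v$ is contained in the image of $\kappa_T$;
\item $\int_C v\,\alpha_0\cdots\alpha_s\neq0$.
\end{enumerate}
\end{defn}

The product $\alpha_0\cdots\alpha_s$ is a section of $\wedge^sT^*\otimes K_C$, that is, a holomorphic $1$-form on $C$.
The second condition asks that $v$ does not vanish on this form.

\begin{example}\label{ex:elliptic}
An elliptic curve over a point is a block of level $0$.
One takes $T=0$ and any non-zero $v$ and $\alpha_0$.
\end{example}

\begin{lem}\label{lem:testclass}
In the situation of Definition \ref{def:block}, regard $v$ and the $\alpha_i$ as classes on $\cJ$, and let $\xi=v\,\alpha_0\cdots\alpha_s\in H_T^{s+1,1}(\cJ)$.
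Then $\xi$ is a test class, and $[k]^*\xi=k^{s+2}\xi$.
\end{lem}
\begin{proof}
For $\varphi\in T^*$, the product $\varphi v\in H_T^{1,1}(\cJ)$ is the image of $\varphi\otimes v$ in the long exact sequence of \eqref{eq:extension}.
It vanishes by the first condition, so $\varphi\,\xi=0$.

Next, $[k]^*v=kv$.
The section $[k]^*\alpha_i-k\alpha_i$ maps to zero in $H^0(J,\Omega_J)$, so it lies in $T^*$.
Since $v$ annihilates $T^*$, we get $[k]^*\xi=k^{s+2}\xi$.
\end{proof}

We can now prove the criterion from which both main results follow.

\begin{prop}\label{prop:criterion}
Let $\cC_i\to B_i$ be blocks of levels $s_i<N$, for $i=1,\dots,n$.
Suppose that, for general $(b_1,\dots,b_n)\in\prod_iB_i$, the curves $\cC_{i,b_i}$ occur as distinct components of a curve of compact type and genus $g$ which is the source of an admissible cover of degree $d$.
Then the monomial $x_{s_1+1}\cdots x_{s_n+1}$ has coefficient zero in every $(g,d)$-relation.
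\end{prop}
\begin{proof}
Let $P$ be a $(g,d)$-relation, which we may take to have degree $n$.
Put $B=\prod_iB_i$ and $\cA=\prod_i\cJ_i$.
Pull each $\cC_i$ back to $B$ and embed it in the $i$-th factor of $\cA$ by its Abel--Jacobi map $\iota_i$.
Call the resulting cycle $Z_i$, and put $Z=\sum_iZ_i$.
By Lemma \ref{lem:specialization} and (A), the cycle $P\ev{Z}$ is algebraically trivial on every fiber.

Choose a general $b\in B$, and for each $i$ choose $T_i$, $v_i$ and $\xi_i$ as in Lemma \ref{lem:testclass}.
Put
$$
T=\bigoplus_iT_i,\qquad j=\sum_is_i,\qquad \xi=\prod_i\mathrm{pr}_i^*\xi_i\in H_T^{n+j,n}(\cA).
$$
Each $T_i^*$ annihilates the $i$-th factor, so $\xi$ is a test class.
Proposition \ref{prop:rigidity} gives
\begin{equation}\label{eq:vanishing}
I(P\ev{Z},\xi)=0.
\end{equation}

We compute the left-hand side one monomial at a time.
A cycle
\begin{equation}\label{eq:term}
[k_1]_*Z_{i_1}*\dots*[k_n]_*Z_{i_n}
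\end{equation}
is the push-forward of $Z_{i_1}\times_B\dots\times_BZ_{i_n}$ by $f(z_1,\dots,z_n)=\sum_ak_az_a$, so Lemma \ref{lem:projection} applies to it.
If some index $i$ does not occur among the $i_a$, then $\mathrm{pr}_i\circ f$ is constant on the fiber over $b$.
In that case $v_i$ pulls back to zero, and \eqref{eq:term} pairs to zero with $\xi$.

Otherwise $(i_1,\dots,i_n)$ is a permutation of $(1,\dots,n)$.
Since $*$ is commutative, \eqref{eq:term} is then the push-forward of $\prod_i\cC_i$ by the product map whose factor in position $i_a$ is $[k_a]\circ\iota_{i_a}$.
By Lemma \ref{lem:testclass} and the K\"unneth formula, its pairing with $\xi$ is
$$
\Lambda\prod_ak_a^{s_{i_a}+2}.
$$
Here $\Lambda$ is a non-zero multiple of $\prod_i\int\iota_i^*\xi_i$ that depends neither on the $k_a$ nor on the permutation.
The second condition in Definition \ref{def:block} gives $\Lambda\neq0$.

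Summing with the coefficients \eqref{eq:vandermonde}, we obtain
$$
I(Z^{[t_1]}*\dots*Z^{[t_n]},\xi)=\Lambda\cdot\#\{\pi\in S_n\mid t_a=s_{\pi(a)}\text{ for all }a\}.
$$
Thus $I(P\ev{Z},\xi)$ is a non-zero constant times the coefficient of $x_{s_1+1}\cdots x_{s_n+1}$ in $P$, and \eqref{eq:vanishing} completes the proof.
\end{proof}

\subsection{Trigonal curves}
For $\gamma\geq1$, call a \emph{link of genus $\gamma$} a connected triple cover of $\PP^1$ that is totally ramified over $0$ and $\infty$ and simply branched over $2\gamma$ further points.
Its source has genus $\gamma$ by the Riemann--Hurwitz formula.
Links exist for any position of the branch points: take as monodromy a $3$-cycle, its inverse, and $2\gamma$ copies of one transposition.
They have no automorphisms as covers, because the monodromy group is $S_3$.

The links of genus $3$ with simple branch points $1,t_1,\dots,t_5$ are therefore parametrized by a finite \'etale cover of an open subset of $\CC^5$, and this cover carries a universal curve.
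Let $\cC\to B$ be the universal curve over one connected component.
The point over $0$ gives a section.

\begin{lem}\label{lem:quartic}
The family $\cC\to B$ is a block of level $1$.
\end{lem}
\begin{proof}
A curve with maps of degrees $2$ and $3$ to $\PP^1$ is birational to a curve of bidegree $(2,3)$ on $\PP^1\times\PP^1$, so it has genus at most $2$.
Every fiber $C$ is therefore a smooth plane quartic.
In particular $\operatorname{Sym}^2H^0(K_C)\cong H^0(K_C^2)$, and $H^1(C,T_C)$ is the six-dimensional space of symmetric bilinear forms on $H^0(K_C)$.

The moduli map $B\to M_3$ has finite fibers.
Indeed, the points $x,x'\in C$ over $0$ and $\infty$ satisfy $h^0(3x)=h^0(3x')\geq2$, so they are among the finitely many Weierstrass points.
They determine the cover up to a scalar, and only finitely many scalars make $1$ a branch point.
For general $b$, the Kodaira--Spencer map thus identifies $T_bB$ with a hyperplane in $H^1(C,T_C)$.
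This hyperplane is the annihilator of a non-zero element $\nu\in\operatorname{Sym}^2H^0(K_C)$.

The points of the canonical plane are the lines in $H^0(K_C)^*=H^1(C,\cO_C)$, and $\nu$ defines a conic in this plane.
Since $C$ is an irreducible quartic, we can choose a point $[v]$ on the conic that is not on $C$.
The bilinear form $v\otimes v$ annihilates $\nu$, so it equals $\mathrm{KS}(\tau)$ for some $\tau\in T_bB$.
Let $T=\CC\tau$, with dual generator $dt$.
By \eqref{eq:KS},
$$
\kappa_T(\omega)=v(\omega)\,dt\otimes v .
$$
This gives the first condition of Definition \ref{def:block}.

Let $\omega_0,\omega_1$ be a basis of $\ker v=\ker\kappa_T$, and lift it to $\alpha_0,\alpha_1\in H_T^{1,0}(\cC)$.
Write $\alpha_0\wedge\alpha_1=dt\wedge\omega$ with $\omega\in H^0(K_C)$.
We must show that $v(\omega)\neq0$.
If not, then $\omega=\lambda_0\omega_0+\lambda_1\omega_1$ for some constants $\lambda_i$, and
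$$
(\alpha_0-\lambda_1\,dt)\wedge(\alpha_1+\lambda_0\,dt)=0.
$$
These two sections then generate a subsheaf of rank one of $\Omega_{\cC,T}$.
The forms $\omega_0,\omega_1$ have no common zero because $[v]\notin C$, so this subsheaf maps onto $K_C$, and hence isomorphically.
The sequence \eqref{eq:extension} splits, which contradicts $\kappa_T\neq0$.
\end{proof}

\begin{thm}\label{thm:trigonal}
Let $C$ be a very general trigonal curve of genus $g$. Then
$$
R(C)=\QQ[\theta,\eta]/(\theta^a\eta^r \mid a+3r>g).
$$
\end{thm}
\begin{proof}
By Theorem \ref{thm:beauville}, the ring is generated by $\theta$ and $\eta$, and $\theta^a\eta^r=0$ when $a+3r>g$.
It remains to show that a non-constant monomial $x_1^ax_2^r$ with $a+3r\leq g$ occurs in no $(g,3)$-relation.

Take any $r$ fibers of the family of Lemma \ref{lem:quartic}, together with $g-3r$ copies of a fixed link of genus $1$.
Arrange them in a chain, gluing the point over $\infty$ of each link to the point over $0$ of the next, and glue the targets in the same way.
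At each of the two ends, attach the cover $z\mapsto z^3-3z$ of $\PP^1$ along its totally ramified point $\infty$.
All nodes have ramification index $3$ on both branches, and all other branching is simple.
The result is an admissible cover of degree $3$, whose source is a chain of genus $3r+(g-3r)=g$.

We apply Proposition \ref{prop:criterion} to the $r$ blocks of level $1$ and to $a$ of the elliptic components, which are blocks of level $0$ by Example \ref{ex:elliptic}.
There are enough elliptic components because $a\leq g-3r$.
\end{proof}

\begin{cor}\label{cor:ceresa}
For a very general trigonal curve $C$ of genus $g$, the class $(C-[-1]_*C)^{*r}$ is non-zero in $\Alg(J)$ if and only if $3r\leq g$.
\end{cor}
\begin{proof}
By \eqref{eq:CvG} we have $C-[-1]_*C=2C_{(1)}$.
The Fourier transform of its $r$-th power is $(-2\eta)^r$.
\end{proof}

\subsection{Curves of higher gonality}
We now need blocks of every level.
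Fix $s\geq0$ and put $e=s+3$.
Let $B\subset\CC^s$ be the open set on which
$$
f_t(x)=x(x-1)(x-t_1)\cdots(x-t_s)
$$
has distinct roots.
Let $\cC^s\to B$ be the family of smooth plane curves of degree $e$ with affine equation $y^e=f_t(x)$.
They have genus $(s+1)(s+2)/2$ and a single point at infinity, which gives a section.
Along that section $u=y/x$ is a coordinate on the fibers, $1/x$ is a unit times $u^e$, and $y$ is a unit times $u^{1-e}$.

\begin{lem}\label{lem:ikeda}
The family $\cC^s\to B$ is a block of level $s$.
On a general fiber, $y$ defines a cover of $\PP^1$ of degree $s+2$ that is totally ramified over $\infty$ and simply branched elsewhere.
\end{lem}
\begin{proof}
The group $\mu_e$ acts on the family by scaling $y$.
Its eigenspaces in $H^0(C,K_C)$ are
$$
V_l=\operatorname{span}\{x^a\,dx/y^l\mid 0\leq a\leq l-2\},\qquad 2\leq l\leq e-1 .
$$
In particular $V_2$ is spanned by $dx/y^2$.
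Let $v$ be the functional that takes the value $1$ on $dx/y^2$ and vanishes on the other $V_l$.
We take $T=T_tB$.

The first condition of Definition \ref{def:block} is empty if $s=0$, so assume $s\geq1$ while checking it.
Let $\omega_a=x^a\,dx/y^{e-2}\in V_{e-2}$, for $0\leq a\leq s-1$.
The Kodaira--Spencer classes are $\mu_e$-invariant, so by \eqref{eq:KS} the functionals $\kappa_T(\omega_a)(\tau)$ vanish on $V_l$ for $l\neq2$.
Hence $\kappa_T(\omega_a)=\varphi_a\otimes v$, where
$$
\varphi_a(\partial_{t_i})=\mathrm{KS}(\partial_{t_i})\cdot\frac{x^a\,dx^2}{f_t(x)}.
$$
Away from the point $(t_i,0)$, the vector $\partial_{t_i}$ has a regular lift to $\cC^s$ that keeps $x$ constant.
Near that point it has a regular lift that keeps $x-t_i$ constant.
The two lifts differ by $\partial_x$.
Up to a common non-zero factor, we therefore have
$$
\varphi_a(\partial_{t_i})=\Res_{x=t_i}\frac{x^a\,dx}{f_t(x)}=\frac{t_i^a}{f_t'(t_i)} .
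$$
This $s\times s$ matrix is invertible, so the $\varphi_a$ span $T^*$, as required.

For the second condition, consider the $1$-forms on the total space
$$
\alpha_0=y\,d\log\frac{x-1}{x},\qquad \alpha_i=y\,d\log\frac{x-t_i}{x}\quad(1\leq i\leq s).
$$
They are regular on the affine part, because the logarithmic poles lie along $y=0$.
They are regular at infinity, because there $d\log(1-1/x)$ and $d\log(1-t_i/x)$ are divisible by $u^{e-1}$.
Since $\alpha_0=y\,dx/(x(x-1))$ and $\alpha_i\equiv-y\,dt_i/(x-t_i)$ modulo $dx$, we get
$$
\alpha_0\wedge\dots\wedge\alpha_s=\pm\frac{y^{s+1}\,dx}{f_t(x)}\wedge dt_1\wedge\dots\wedge dt_s=\pm\frac{dx}{y^2}\wedge dt_1\wedge\dots\wedge dt_s .
$$
The functional $v$ does not vanish on $dx/y^2$, so $\cC^s$ is a block of level $s$.

Finally, the only pole of $y$ is the point at infinity, and it has order $e-1=s+2$.
The other ramification points of $y$ are the points where $f_t'(x)=0$.
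For general $t$ the critical points of $f_t$ are simple, and its critical values are distinct and non-zero.
The branching of $y$ away from $\infty$ is then simple.
\end{proof}

We will attach these blocks to a central component, provided by the next lemma.

\begin{lem}\label{lem:spine}
Let $n\geq1$ and $0\leq s_1,\dots,s_n\leq d-2$.
For every integer $\gamma\geq\frac12\sum_i(s_i+1)$ there is a connected cover $D\to\PP^1$ of degree $d$ and genus $\gamma$ whose monodromy is an $(s_i+2)$-cycle over distinct points $z_1,\dots,z_n$, and which is otherwise simply branched, over at least two points.
\end{lem}
\begin{proof}
Choose any cycles of the given lengths in $S_d$, and let $c$ be the number of orbits of their product.
The inverse of this product is a product of $d-c$ transpositions, which generate a group with the same orbits.
Append these transpositions, followed by $c-1$ pairs of equal transpositions that join the orbits.
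The resulting tuple has trivial product and generates a transitive group.

By the Riemann existence theorem it defines a connected cover with $d+c-2\geq2$ simple branch points besides the $z_i$.
Its genus $\gamma_0$ satisfies
$$
2\gamma_0=\sum_i(s_i+1)+c-d\leq\sum_i(s_i+1).
$$
Each further pair of equal transpositions raises the genus by one.
\end{proof}

\begin{thm}\label{thm:dgonal}
Let $C$ be a very general $d$-gonal curve of genus $g$.
If $\sum_ii(i+2)a_i\leq2g$, then the monomial $p_1^{a_1}\cdots p_{d-1}^{a_{d-1}}$ occurs in no relation among the $p_i$.
In particular these monomials are linearly independent, and $R(C)$ agrees with the polynomial ring on $p_1,\dots,p_{d-1}$ in codimension at most $2g/(d+1)$.
\end{thm}
\begin{proof}
The constant monomial occurs in no relation.
Write any other monomial as $p_{s_1+1}\cdots p_{s_n+1}$ with $0\leq s_i\leq d-2$.
The hypothesis reads $\sum_i(s_i+1)(s_i+3)\leq2g$, so the integer
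$$
\gamma=g-\sum_i\frac{(s_i+1)(s_i+2)}2
$$
is at least $\frac12\sum_i(s_i+1)$.
Let $D\to\PP^1$ be a cover of genus $\gamma$ as in Lemma \ref{lem:spine}, and let $C_i$ be a general fiber of $\cC^{s_i}$.

For each $i$, attach a new line to the target by gluing its point $\infty$ to $z_i$.
Over this line place the cover $y:C_i\to\PP^1$, glued at infinity to the ramification point of $D$ over $z_i$.
Both branches at this node have index $s_i+2$.
At each of the other $d-s_i-2$ points of $D$ over $z_i$, attach a rational curve that maps isomorphically to the new line.
By Lemma \ref{lem:ikeda} this is an admissible cover of degree $d$, and its source is of compact type and genus $g$.
Proposition \ref{prop:criterion} now gives the first statement.

A monomial in $p_1,\dots,p_{d-1}$ of codimension $\sum_iia_i\leq2g/(d+1)$ satisfies the hypothesis, because $i+2\leq d+1$.
Together with \eqref{eq:CvG}, this gives the last statement.
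\end{proof}

\end{document}
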